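# Low-rate Reed–Muller codes: matricization and PCA decoding beyond the exponent $2^{-r}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Reed–Muller code of fixed order $r$ and length $n$ can be decoded by exhaustive search from random errors of rate $(1-n^{-\theta})/2$ for every $\theta<1/2$. How large $\theta$ can be for a polynomial-time decoder is a long-standing question, and the best known exponent has remained $2^{-r}$ since 2004. We raise it to
$$\theta_r=\frac{r+1}{4(2^r-1)},$$
which is larger for every $r\ge3$, by a factor that grows linearly in $r$. The decoder arranges the $r$th derivatives of the received word into a matrix whose mean has rank one, and applies principal components analysis (PCA). It takes $O(n^r\log^2n)$ operations and extends to every binary memoryless symmetric channel. We also show that all polynomial estimators of small logarithmic degree fail beyond an explicit exponent $\bar\theta_r<2\theta_r$. Thus the low-degree threshold exponent has order $r2^{-r}$. The lower bound rests on a new inequality for the affine dimension of connected sets of coordinates.

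## 1 Introduction

Reed–Muller codes are among the oldest error-correcting codes, and they recur throughout complexity theory, learning and cryptography. Their performance under maximum-likelihood decoding is now well understood in many regimes. Efficient decoders lag far behind, and closing this gap is a central open problem of the subject (Abbe, Shpilka and Ye, 2021).

We study the classical low-rate regime, in which the order $r\ge2$ is fixed and the length grows. Let $V=\mathbb F_2^m$ and $n=2^m$. A codeword of $\mathrm{RM}(m,r)$ is a vector $s(x)=(-1)^{P(x)}$, $x\in V$, where $P$ is a polynomial of degree at most $r$. The binary symmetric channel with bias $\varepsilon$ outputs conditionally independent signs $\bar y(x)$ with
$$\Pr\{\bar y(x)=s(x)\}=\frac{1+\varepsilon}{2}.\tag{1.1}$$
A decoder *attains the exponent* $\theta^*$ if, for each $\theta<\theta^*$, it recovers $s$ with probability tending to one when $\varepsilon=n^{-\theta}$.

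Maximum likelihood attains $1/2$, but it searches through $2^{\Theta(m^r)}$ codewords. Dumer (2004) attained $2^{-r}$ efficiently. To our knowledge, no polynomial-time decoder has been shown to attain a larger exponent for any $r\ge2$. We show that $2^{-r}$ can be exceeded for every $r\ge3$, and we determine the best exponent for low-degree estimators within a factor of two.

### 1.1 Motivation: matricization of the derivative array

The $r$th derivatives of $P$ are constant. Hence, for an $r$-dimensional subspace $H\subset V$, the product $\tau(H)=\prod_{z\in x+H}s(z)$ does not depend on $x$. Omit the base point from the corresponding noisy product and put
$$\mathcal X(x,H)=\prod_{z\in(x+H)\setminus\{x\}}\bar y(z),\qquad \mathbb E\,\mathcal X(x,H)=\varepsilon^{2^r-1}s(x)\tau(H).\tag{1.2}$$
With the base point as the row index and all $r$ directions merged into the column index, this is an $n\times\Theta(n^r)$ matrix. Its mean has rank one, and the left singular vector of the mean is proportional to the codeword.

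If the entries were independent, PCA along the short mode would succeed once $\varepsilon^{2^r-1}\gg(n\cdot n^r)^{-1/4}$, that is, once $\varepsilon\gg n^{-\theta_r}$. This is only a heuristic, because all entries are functions of the same $n$ bits. We prove that, after an explicit part of the Gram matrix is deleted, the dependence costs at most a logarithmic factor.

### 1.2 Related works

**Decoders for low-rate codes.** The majority-logic decoder of Reed (1954) attains the exponent $2^{-r-1}$ (Krichevskiy, 1970). Sidel'nikov and Pershakov (1992) attained $1/4$ for $r=2$, and located the maximum-likelihood threshold at $\varepsilon\asymp m^{r/2}n^{-1/2}$. The recursive decoders of Dumer (2004, 2006) work for $\varepsilon\gtrsim(m/n)^{1/2^r}$ in $O(n\log n)$ operations.

Later work mainly addresses other regimes. Recursive projection-aggregation (Ye and Abbe, 2020) has been analysed for fixed channels and slowly growing order (Fathollahi, Rameshwar and Lalitha, 2026). The algebraic decoder of Saptharishi, Shpilka and Volk (2017) handles orders $o(\sqrt m)$, but its guarantee requires a bias of order at least $m^{-1/2}$.

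The closest decoders in design are those of Santi, Häger and Pfister (2018), who run iterative algorithms on the minimum-weight parity checks and evaluate them numerically. Our Gram matrix uses the same checks.

**Unfolding and matrix chaos.** The fourth-root threshold in Subsection 1.1 is familiar from tensor PCA (Richard and Montanari, 2014; Hopkins, Shi and Steurer, 2015). Deleting the diagonal of a Gram matrix is also standard; see Florescu and Perkins (2016). Bounding a matrix chaos by its unfoldings goes back to Haagerup and Pisier (1993). We use the iterated Rosenthal method of Bandeira, Lucca, Nizić-Nikolac and van Handel (2025), and prove the version that we need.

**Other works.** Our lower bound uses the cumulant method of Schramm and Wein (2022) and the Kneser theorem for codes of Mirandola and Zémor (2015). Applied directly, the latter gives a barrier at exponent $1/(2r)$. We reach order $r2^{-r}$ by combining it with the Frobenius map and a differential form of the maximal-rank argument for matrix spaces (cf. Flanders, 1962). Ward (1992) proved a related dimension bound under a weight-divisibility hypothesis, which is not available here.

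### 1.3 Organization

Section 2 describes the decoder. Section 3 states the assumptions and results, and Section 4 concludes. Proofs are in the Supplementary.

## 2 PCA decoding

Let $y\in\mathbb R^V$ be the channel output. For model (1.1), one may take any positive multiple of $\bar y$.

Let $Q=\mathbb F_2^{r+1}$, fix distinct points $a,b\in Q$, and write
$$Q^\circ=Q\setminus\{a,b\},\qquad q=|Q^\circ|=2^{r+1}-2.$$
Note that $2\theta_r=(r+1)/q$. Let $\Phi$ be the set of injective affine maps $Q\to V$, and let $e_x$ denote a coordinate vector. Define
$$\mathbf M=\sum_{\phi\in\Phi}\Big\{\prod_{z\in Q^\circ}y(\phi(z))\Big\}\,e_{\phi(a)}e_{\phi(b)}^{\top}.\tag{2.1}$$
The affine group of $Q$ is doubly transitive. Therefore $\mathbf M$ is symmetric and does not depend on the choice of $a,b$.

**Algorithm 1.**

1. Draw $v_0\in\mathbb R^V$ with independent entries, uniform on $\{1,\dots,n^2\}$.
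2. Compute $v=\mathbf M^{4m}v_0$ by repeated multiplication, using Proposition 2 of the Supplementary.
3. Apply Reed's decoder to $\operatorname{sign}(v)$, with $\operatorname{sign}(0)=1$, and obtain a codeword $\hat s$.
4. Return $\hat s$ if $\langle\hat s,y\rangle>0$, and $-\hat s$ otherwise.

Reed's decoder corrects every pattern of fewer than $2^{-r-1}n$ errors in $O(nm^r)$ operations.

**Remark 1.** (Relation to the Gram matrix) For $y=\bar y$ and $x\ne x'$,
$$\mathbf M(x,x')=|\mathrm{GL}_r(\mathbb F_2)|\sum_{H\not\ni x+x'}\mathcal X(x,H)\mathcal X(x',H).$$
Each omitted term equals $\bar y(x)\bar y(x')$. Keeping these terms would add a rank-one component along the received word itself.

**Remark 2.** (Implementation) On the channel (1.1), the decoder does not need to know $\varepsilon$. With $y=\bar y$, it uses only integers of $O(\log^2n)$ bits.

## 3 Theoretical results

### 3.1 Assumptions

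**Assumption 1.** *Symmetric noise.* We have $y(x)=s(x)\xi(x)$, where the $\xi(x)$ are i.i.d., independent of $s$, and satisfy $|\xi|\le1$ and $\mathbb E\xi=\mathbb E\xi^2=\eta>0$. The law of $\xi$ may depend on $n$.

This covers every binary memoryless symmetric channel of positive capacity. Take $y(x)$ to be the posterior mean of a uniform input sign given the output at $x$. Symmetry gives $y=s\xi$, and $\mathbb E\xi=\mathbb E(sy)=\mathbb Ey^2$. The capacity in bits lies between $\eta/(2\ln2)$ and $\eta$. For model (1.1), we have $y=\varepsilon\bar y$ and $\eta=\varepsilon^2$.

**Assumption 2.** *Random codeword.* The codeword $s$ is uniform on $\mathrm{RM}(m,r)$, and $\bar y$ follows (1.1) with $\varepsilon=n^{-\theta}$ for a fixed $\theta>0$.

Assumption 2 is used only for the low-degree results.

### 3.2 Theoretical properties

**Theorem 3.1.** *Fix $r\ge2$. There is a constant $c_r$ such that the following holds for all sufficiently large $m$. If Assumption 1 holds with*
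$$\eta\ge c_r\,m\,n^{-2\theta_r},$$
*then, for every codeword $s$, Algorithm 1 returns $s$ with probability at least $1-2n^{-2}$. It uses $O(n^r\log^2n)$ arithmetic operations.*

On the binary symmetric channel, the condition reads $\varepsilon\ge\sqrt{c_rm}\,n^{-\theta_r}$. If each symbol is in addition revealed only with probability $\gamma$, then $\eta=\gamma\varepsilon^2$. So at a constant noise rate, an expected number $O(n^{1-2\theta_r}\log n)$ of random evaluations suffices to recover $P$ in time polynomial in $n$.

We next bound how much further low-degree methods can go. For $S\subset V$, let $R_S\subset\mathbb F_2^S$ consist of the restrictions to $S$ of polynomials of degree at most $r$. Call $S$ *connected* if there is no partition $S=S_1\sqcup S_2$ into nonempty sets with $R_S=R_{S_1}\oplus R_{S_2}$. For example, the support of a minimal parity check is connected. Write $\dim S$ for the dimension of the affine hull of $S$, and put
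$$\bar\theta_r=\frac{r-1}{2\,(2^r+r-5+2^{2-r})}.$$

**Theorem 3.2.** *Let $r\ge2$. Every connected set $S$ with $|S|\ge2$ satisfies*
$$\dim S\le2\bar\theta_r\,(|S|-2).$$

An affine subspace of dimension $r+1$ is connected and has $\dim S=2\theta_r(|S|-2)$. Moreover,
$$\theta_r\le\bar\theta_r\le\frac{r-1}{2(2^r-2)}<2\theta_r,$$
so Theorem 3.2 is sharp within a factor of two.

Fix distinct points $x_0,x_1\in V$, and define
$$\mathrm{MMSE}_d=\inf_{\deg f\le d}\mathbb E\{f(\bar y)-s(x_0)s(x_1)\}^2,$$
where $f$ ranges over real polynomials. The trivial estimator $f=0$ has error $1$.

**Theorem 3.3.** *Fix $r\ge2$, suppose that Assumption 2 holds, and let $m\to\infty$.*

*(i) If $\theta<\theta_r$, there is a constant $d=d(r,\theta)$ such that $\mathrm{MMSE}_d\to0$.*

*(ii) If $\theta>\bar\theta_r$ and $d\le(\theta-\bar\theta_r)m$, then*
$$\mathrm{MMSE}_d\ge1-O\big(m^4n^{-(\theta-\bar\theta_r)}\big).$$

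**Remark 3.** (Comparison of exponents) Table 1 lists the exponents; a larger value means that more noise is tolerated. For $r=2$, the two bounds coincide with the classical exponent $1/4$, which is therefore the exact low-degree threshold.

**Table 1.** Noise exponents for $\mathrm{RM}(m,r)$.

| Method | $r=2$ | $r=3$ | $r=4$ | $r=10$ |
|---|---|---|---|---|
| Majority logic | $1/8$ | $1/16$ | $1/32$ | $0.00049$ |
| Recursive decoding | $1/4$ | $1/8$ | $1/16$ | $0.00098$ |
| **Algorithm 1**, $\theta_r$ | $1/4$ | $1/7$ | $1/12$ | $0.00269$ |
| Low-degree barrier, $\bar\theta_r$ | $1/4$ | $2/13$ | $6/61$ | $0.00437$ |
| Maximum likelihood | $1/2$ | $1/2$ | $1/2$ | $1/2$ |

## 4 Conclusion

PCA on the matricized derivative array decodes Reed–Muller codes of every fixed order $r\ge3$ beyond the exponent $2^{-r}$ in polynomial time. Its exponent has order $r2^{-r}$, which is the best possible order for low-degree estimators.

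Two questions remain open. The first is the exact low-degree exponent between $\theta_r$ and $\bar\theta_r$ for $r\ge3$. The second is whether some other efficient method approaches capacity. Theorem 3.3 does not exclude this, since algebraic algorithms can escape low-degree bounds (see Błasiok, Lou, Rosen and Sudan, 2026).

---

# Supplementary material

Section S1 establishes two properties of $\mathbf M$. Section S2 proves the theorems, and Section S3 contains the lemmas. Throughout, $m\ge r+1$, and $C$ denotes constants that depend only on $r$. The operator, Frobenius and Schatten norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_p$.

## S1 Properties of the Gram matrix

Put $\nu=\prod_{i=1}^r(n-2^i)\ge(n/2)^r$, and define
$$\mu=n\nu\eta^q,\qquad \boldsymbol\Pi=\frac{ss^\top}{n},\qquad \boldsymbol\Delta=\frac{\mathbf M}{\mu}-\boldsymbol\Pi,\qquad \rho=\Big(\frac{4m}{\eta\,n^{2\theta_r}}\Big)^{1/2}.$$

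**Proposition 1.** *If Assumption 1 holds and $\rho\le1$, then $(\mathbb E\|\boldsymbol\Delta\|^{4m})^{1/(4m)}\le C\rho$.*

*Proof.* For $\phi\in\Phi$, the polynomial $P\circ\phi$ has degree at most $r$ in $r+1$ variables, so it sums to zero over $Q$. Hence
$$\prod_{z\in Q^\circ}s(\phi(z))=s(\phi(a))\,s(\phi(b)).$$
It follows that
$$\mathbf M=\operatorname{diag}(s)\,\mathbf M_\xi\operatorname{diag}(s),\tag{S1.1}$$
where $\mathbf M_\xi$ is (2.1) with $\xi$ in place of $y$. We may therefore assume that $s=\mathbf 1$.

Write $\xi=\eta+\zeta$. Then $\mathbb E\zeta=0$, $\mathbb E\zeta^2\le\eta$ and $|\zeta|\le2$. Exactly $\nu$ maps in $\Phi$ send $(a,b)$ to a given pair of distinct points. Expanding the products gives
$$\boldsymbol\Delta=-\frac{\mathbf I}{n}+\frac1{n\nu}\sum_{\emptyset\ne T\subset Q^\circ}\eta^{-|T|}\mathbf G_T,\qquad \mathbf G_T=\sum_{\phi\in\Phi}\Big\{\prod_{z\in T}\zeta(\phi(z))\Big\}e_{\phi(a)}e_{\phi(b)}^\top.\tag{S1.2}$$

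Fix $T$. We apply Lemma 2 with
$$\mathbf B_i=\sum_{\phi\in\Phi:\ \phi|_T=i}e_{\phi(a)}e_{\phi(b)}^\top,\qquad i\in V^T.$$
For $T_1\cup T_2=T$, put $X_1=T_1\cup\{a\}$ and $X_2=T_2\cup\{b\}$. The rows and columns of the unfolding $\mathbf B^{T_1,T_2}$ are indexed by maps $X_1\to V$ and $X_2\to V$, respectively. Each entry counts the $\phi\in\Phi$ that extend both maps.

A map $X_j\to V$ has at most $n^{r+1-\dim X_j}$ affine extensions to $Q$. This bounds the row sums for $j=1$ and the column sums for $j=2$. Both sets are proper subsets of $Q$, since $b\notin X_1$ and $a\notin X_2$. Schur's test and Lemma 1 now give
$$\|\mathbf B^{T_1,T_2}\|\le n^{r+1-(\dim X_1+\dim X_2)/2}\le n^{r+1-\theta_r(|T_1|+|T_2|)}.$$
By Lemma 2,
$$(\mathbb E\|\mathbf G_T\|^{4m})^{1/(4m)}\le C\eta^{|T|}n^{r+1}\sum_{T_1\cup T_2=T}\rho^{|T_1|+|T_2|}\le C\eta^{|T|}n^{r+1}\rho.$$
Substitute this into (S1.2), and use $1/n\le\rho$. $\square$

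**Proposition 2.** *For $v\in\mathbb R^V$, the product $\mathbf Mv$ can be computed in $O(n^rm)$ operations.*

*Proof.* Write $Q=\mathbb F_2^{r-1}\times\mathbb F_2\times\mathbb F_2$, with $a=(0,0,0)$ and $b=(0,1,1)$. An affine map with $\phi(a)=x$ has the form
$$\phi(\omega,i,j)=x+\sum_{l=1}^{r-1}\omega_lh_l+ik+jk'.$$
It is injective exactly when the $h_l$ are independent and $k,k'$ are independent modulo $H=\operatorname{span}(h_1,\dots,h_{r-1})$.

Fix one of the at most $n^{r-1}$ independent tuples $(h_l)$. For $x\in V$ and $X\in V/H$, put
$$y^-(x)=\prod_{z\in(x+H)\setminus\{x\}}y(z),\qquad Y(X)=\prod_{z\in X}y(z),\qquad Z(X)=\sum_{z\in X}y^-(z)v(z).$$
These arrays cost $O(n)$ operations. With $X=x+H$, the contribution of the tuple to $(\mathbf Mv)(x)$ is
$$|H|\,y^-(x)\sum_{U,U'}Y(X+U)\,Y(X+U')\,Z(X+U+U'),$$
where $U,U'\in V/H$ range over linearly independent pairs. Removing the cases $U=0$, $U'=0$ and $U=U'$ from the unrestricted sum shows that the last sum equals
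$$(Y*Y*Z)(X)-2Y(X)\langle Y,Z\rangle-Z(X)\langle Y,Y\rangle+2Y(X)^2Z(X).$$
The fast Hadamard transform computes the convolution in $O(nm)$ operations. $\square$

## S2 Theoretical proofs

### Proof of Theorem 3.1

The operation count follows from Proposition 2. Let $\delta=2^{-r-2}$. Choose $c_r\ge4$ so large that $2C\rho\le\delta$, with $C$ as in Proposition 1. By Markov's inequality, $\|\boldsymbol\Delta\|\le\delta$ except with probability $2^{-4m}=n^{-4}$. We work on this event.

By Weyl's inequality, $\mathbf M/\mu$ has one eigenvalue $\lambda\ge1-\delta$, and all its other eigenvalues have modulus at most $\delta$. Let $w$ be a unit eigenvector for $\lambda$. The identity
$$\lambda(\mathbf I-\boldsymbol\Pi)w=(\mathbf I-\boldsymbol\Pi)\boldsymbol\Delta w$$
gives $\sin\angle(w,s)\le2\delta$, where angles are taken between lines.

Some coordinate of $w$ has modulus at least $n^{-1/2}$. Given $y$ and the other entries of $v_0$, at most one value of the corresponding entry makes $|\langle w,v_0\rangle|<n^{-1/2}/2$. Also $\|v_0\|\le n^{5/2}$. Hence $\tan\angle(v_0,w)\le2n^3$, except with probability $n^{-2}$.

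Each multiplication by $\mathbf M$ at least halves this tangent. For large $m$, we obtain
$$\sin\angle(v,s)\le2\delta+2/n\le3\delta.$$
So there is $c\ne0$ with $\|cv-s\|^2\le9\delta^2n<2^{-r-1}n$. Every coordinate at which $\operatorname{sign}(v)$ differs from $\operatorname{sign}(c)s$ contributes at least $1$ to this squared norm. Since $-s$ is also a codeword, Step 3 returns $\operatorname{sign}(c)s$.

Finally, $\theta_r\le1/4$ implies $n\eta^2\ge m^2$. By Hoeffding's inequality, $\langle s,y\rangle=\sum_x\xi(x)$ is positive except with probability $e^{-m^2/2}$. In that case Step 4 returns $s$. For large $m$, the three failure probabilities sum to at most $2n^{-2}$. $\square$

### Proof of Theorem 3.2

Put $D=\dim S$. Let $g_0=1,g_1,\dots,g_D\in\mathbb F_2^S$ be a basis of the affine functions on $S$. The products of $r$ of these functions, with repetitions allowed, span $R_S$. Since $S$ is connected and $|S|\ge2$, we have $\dim R_S\le|S|-1$.

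We work in the algebra $\mathbb K^S$ with coordinatewise multiplication, where $\mathbb K=\mathbb F_2(t_0,\dots,t_D)$ is a field of rational functions. Let $\mathcal A$ be the $\mathbb K$-span of the $g_i$, let $\mathcal R$ be the $\mathbb K$-span of $R_S$, and put
$$u=\sum_{i=0}^Dt_ig_i.$$
Every coordinate of $u$ involves $t_0$, so $u$ is invertible. Since $g_i^2=g_i$, we also have
$$u^{2^l}=\sum_it_i^{2^l}g_i\in\mathcal A\qquad(l\ge0).\tag{S2.1}$$
Define
$$L_j=\sum_{0\le i<j}u^i\mathcal A,\qquad \ell_j=\dim L_j,\qquad J=2^{r-1},\qquad N=2^r-1.$$
An integer $0\le i<N$ has at most $r-1$ ones in its binary expansion. By (S2.1), $L_N\subset\mathcal R$. Thus
$$\ell_1-1=D,\qquad \ell_N-1\le|S|-2.\tag{S2.2}$$

*Step 1: only constants stabilize $L_N$.* By Lemma 3, it suffices to consider an indicator function $1_{S'}$ with $1_{S'}L_N\subset L_N$. Then $1_{S'}g_iu^{J-1}\in\mathcal R$ for every $i$. By (S2.1),
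$$u^{J-1}=\sum_{i_0,\dots,i_{r-2}}t_{i_0}t_{i_1}^2\cdots t_{i_{r-2}}^{2^{r-2}}\;g_{i_0}\cdots g_{i_{r-2}}.$$
Distinct tuples give distinct monomials in the $t_i$, by uniqueness of binary expansions.

Take any $\mathbb F_2$-linear functional vanishing on $R_S$, and extend it $\mathbb K$-linearly. Applying it to $1_{S'}g_iu^{J-1}$ and comparing coefficients shows that it vanishes on each $1_{S'}g_ig_{i_0}\cdots g_{i_{r-2}}$. Hence $1_{S'}R_S\subset R_S$. Connectedness forces $S'=\emptyset$ or $S'=S$.

*Step 2: a doubling inequality.* For $j\ge1$ with $2j\le N$, put
$$E_j=\sum_{0\le i<j}u^{2i}\mathcal A,\qquad K_j=\{f\in E_j:uf\in E_j\}.$$
The generators $u^{2i}g_l$ of $E_j$ are the coordinatewise squares of the generators $u^ig_l$ of $L_j$. In characteristic two, squaring the entries of a matrix squares its minors and so preserves its rank. Therefore $\dim E_j=\ell_j$. Since $L_{2j}=E_j+uE_j$ and $E_j\cap uE_j=uK_j$,
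$$\ell_{2j}=2\ell_j-\dim K_j.\tag{S2.3}$$

Let $\partial_l=\partial/\partial t_l$ act coordinatewise. It annihilates the generators of $E_j$, so $\partial_lE_j\subset E_j$. For $f\in K_j$, this gives
$$g_lf=\partial_l(uf)-u\,\partial_lf\in E_j+uE_j=L_{2j}.$$
Thus $K_j\mathcal A\subset L_{2j}$.

Because $1,u,u^2\in\mathcal A$, the space $E_j$ contains $1,u,\dots,u^{2j}$. Hence $K_j$ contains $1,u,\dots,u^{2j-1}$. The last two facts about $K_j$ give
$$K_jL_{N-2j+1}=L_N.$$
By Step 1 and Lemma 3, $\dim K_j-1\le\ell_N-\ell_{N-2j+1}$. Together with (S2.3), this yields
$$\ell_{2j}-1\ge2(\ell_j-1)-(\ell_N-\ell_{N-2j+1}).\tag{S2.4}$$

*Step 3: iteration.* Multiplication by $u$ maps $L_j/L_{j-1}$ onto $L_{j+1}/L_j$. The increments $\ell_{j+1}-\ell_j$ are therefore nonincreasing. Let
$$\sigma=\frac{\ell_N-\ell_J}{J-1}$$
be the mean of the last $J-1$ increments up to $N$. For $2j\le J$, monotonicity gives $\ell_N-\ell_{N-2j+1}\le(2j-1)\sigma$. Applying (S2.4) with $j=1,2,4,\dots,J/2$, we obtain
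$$\ell_J-1\ge JD-\sigma\sum_{l=1}^{r-1}2^{r-1-l}(2^l-1)=JD-\{(r-2)J+1\}\sigma.$$
Add $\ell_N-\ell_J=(J-1)\sigma$, and set $B=(r-3)J+2\ge0$. Then
$$\ell_N-1\ge JD-B\sigma.\tag{S2.5}$$
The $2J-2$ increments between $\ell_1$ and $\ell_N$ have mean at least $\sigma$, so
$$\ell_N-1\ge D+(2J-2)\sigma.\tag{S2.6}$$
Multiply (S2.5) by $2J-2$ and (S2.6) by $B$, and add. The terms in $\sigma$ cancel, and $2J-2+B=(r-1)J$. Dividing by $J$ gives
$$(r-1)(\ell_N-1)\ge(2^r+r-5+2^{2-r})\,D.$$
The theorem follows from (S2.2). $\square$

### Proof of Theorem 3.3

(i) Take $y=\varepsilon\bar y$, so that $\rho=2\sqrt m\,n^{-(\theta_r-\theta)}$. Fix an integer $k\ge1/(\theta_r-\theta)$, and let
$$\mathbf F=(\mathbf M/\mu)^k=(\boldsymbol\Pi+\boldsymbol\Delta)^k.$$
In the expansion, $\boldsymbol\Pi^k=\boldsymbol\Pi$ and $\|\boldsymbol\Delta^k\|_F\le\sqrt n\|\boldsymbol\Delta\|^k$. Every other word has rank at most one, and norm at most $\|\boldsymbol\Delta\|^j$ for some $1\le j<k$. For large $m$, Proposition 1 gives
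$$(\mathbb E\|\mathbf F-\boldsymbol\Pi\|_F^2)^{1/2}\le\sqrt n\,(C\rho)^k+2^kC\rho\longrightarrow0.$$

By (S1.1), the squared entries of $\mathbf F-\boldsymbol\Pi$ depend only on $\xi$. The affine group of $V$ is doubly transitive, preserves the law of $\xi$, and commutes with the construction (2.1). So all off-diagonal entries have the same second moment. Consequently
$$\mathbb E\{n\mathbf F(x_0,x_1)-s(x_0)s(x_1)\}^2\le\frac{n}{n-1}\,\mathbb E\|\mathbf F-\boldsymbol\Pi\|_F^2\longrightarrow0.$$
The estimator $n\mathbf F(x_0,x_1)$ has degree at most $qk$.

(ii) Put $\psi=s(x_0)s(x_1)$. For $\beta\subset V$, let $\kappa_\beta$ be the joint cumulant of $\psi$ and the variables $s(x)$, $x\in\beta$. In particular, $\kappa_\emptyset=\mathbb E\psi=0$.

We first derive the bound of Schramm and Wein (2022) in this setting. We may take $f$ to be multilinear of degree at most $d$. Put $f_\beta=\mathbb E(\partial_\beta f)(\varepsilon s)$, where $\partial_\beta$ is the mixed partial derivative in the coordinates of $\beta$. Taylor's formula gives
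$$f(\bar y)=\sum_\beta(\partial_\beta f)(\varepsilon s)\prod_{x\in\beta}\{\bar y(x)-\varepsilon s(x)\}.$$
Given $s$, the products are orthogonal and have second moments $(1-\varepsilon^2)^{|\beta|}$. By Jensen's inequality,
$$\mathbb Ef(\bar y)^2\ge\sum_\beta(1-\varepsilon^2)^{|\beta|}f_\beta^2.$$
The moment–cumulant formula reads
$$\mathbb E\,\psi\prod_{x\in\alpha}s(x)=\sum_{\beta\subset\alpha}\kappa_\beta\,\mathbb E\prod_{x\in\alpha\setminus\beta}s(x).$$
Applied to each monomial of $f$, it gives $\mathbb E\,\psi f(\bar y)=\sum_\beta\varepsilon^{|\beta|}\kappa_\beta f_\beta$. By the Cauchy–Schwarz inequality,
$$1-\mathrm{MMSE}_d=\sup_{f\ne0}\frac{\{\mathbb E\,\psi f(\bar y)\}^2}{\mathbb Ef(\bar y)^2}\le\sum_{1\le|\beta|\le d}\kappa_\beta^2\Big(\frac{\varepsilon^2}{1-\varepsilon^2}\Big)^{|\beta|}.\tag{S2.7}$$

We now count the sets $\beta$ of size $k\ge1$ with $\kappa_\beta\ne0$. By repeated splitting, partition $S=\beta\cup\{x_0,x_1\}$ into connected sets $S_i$ with $R_S=\bigoplus_iR_{S_i}$. The restrictions of $s$ to the $S_i$ are independent.

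If some $S_i$ contained neither $x_0$ nor $x_1$, the arguments of $\kappa_\beta$ would split into two nonempty independent families, and $\kappa_\beta$ would vanish. So each $S_i$ contains $x_0$ or $x_1$. Moreover,
$$\dim S_i\le2\bar\theta_r\,|S_i\setminus\{x_0,x_1\}|.$$
This is trivial for singletons, and follows from Theorem 3.2 otherwise.

Thus $\beta$ lies in the linear span of $x_0$, $x_1$ and $\lfloor2\bar\theta_rk\rfloor$ further vectors. Since $\bar\theta_r\le1/4$, this span has at most $2^{k+2}$ points. The number of such sets $\beta$ is therefore at most
$$n^{2\bar\theta_rk}\,2^{(k+2)k}.$$

All arguments of $\kappa_\beta$ have modulus one. By the partition formula for cumulants, $|\kappa_\beta|$ is at most the number of ordered partitions of $k+1$ objects. Hence $\kappa_\beta^2\le(k+1)^{2k+2}\le(k+1)^{4k}$. For large $m$ we have $\varepsilon^2\le1/2$, and (S2.7) gives
$$1-\mathrm{MMSE}_d\le\sum_{k=1}^d\Big\{8\cdot2^k(k+1)^4\,n^{-2(\theta-\bar\theta_r)}\Big\}^k.$$
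Since $2^k\le2^d\le n^{\theta-\bar\theta_r}$, the sum is $O(m^4n^{-(\theta-\bar\theta_r)})$. $\square$

## S3 Technical lemmas

**Lemma 1.** *Every nonempty proper subset $X$ of $Q$ satisfies $\dim X\ge2\theta_r(|X|-1)$.*

*Proof.* Let $j=\dim X$. The case $j=0$ is trivial. If $j=r+1$, use $|X|-1\le q$ and $2\theta_rq=r+1$. If $1\le j\le r$, then
$$\frac{|X|-1}{j}\le\frac{2^j-1}{j}\le\frac{2^r-1}{r}\le\frac{2(2^r-1)}{r+1}=\frac1{2\theta_r}.\qquad\square$$

**Lemma 2.** *Let $p=4m$. Let $\zeta(x)$, $x\in V$, be i.i.d. and centered, with $\mathbb E\zeta^2\le\eta$ and $|\zeta|\le2$. Let $T$ be a set of size $k$, where $1\le k\le q$, and let $\mathbf B_i$, $i\in V^T$, be $n\times n$ matrices with nonnegative entries. For possibly overlapping sets with $T_1\cup T_2=T$, define the unfolding*
$$\mathbf B^{T_1,T_2}=\sum_{i\in V^T}\mathbf B_i\otimes e_{i|_{T_1}}e_{i|_{T_2}}^\top.$$
*Then $\mathbf G=\sum_{i\text{ injective}}\mathbf B_i\prod_{z\in T}\zeta(i_z)$ satisfies*
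$$(\mathbb E\|\mathbf G\|^p)^{1/p}\le C\eta^k\sum_{T_1\cup T_2=T}(p/\eta)^{(|T_1|+|T_2|)/2}\,\|\mathbf B^{T_1,T_2}\|.$$

*Proof.* We use the matrix Rosenthal inequality (Mackey et al., 2014, Corollary 7.4). For independent centered Hermitian matrices $\mathbf Y_x$, and $p$ a positive multiple of $4$, it gives
$$\Big(\mathbb E\Big\|\sum_x\mathbf Y_x\Big\|_p^p\Big)^{1/p}\le\sqrt p\,\Big\|\Big(\sum_x\mathbb E\mathbf Y_x^2\Big)^{1/2}\Big\|_p+p\Big(\sum_x\mathbb E\|\mathbf Y_x\|_p^p\Big)^{1/p}.$$
Apply it to the Hermitian dilations of $\zeta(x)\mathbf A_x$, where the $\mathbf A_x$ are fixed rectangular matrices. This yields
$$\begin{aligned}\Big(\mathbb E\Big\|\sum_x\zeta(x)\mathbf A_x\Big\|_p^p\Big)^{1/p}\le{}&\sqrt{p\eta}\,\Big\|\sum_x\mathbf A_x\otimes e_x\Big\|_p+\sqrt{p\eta}\,\Big\|\sum_x\mathbf A_x\otimes e_x^\top\Big\|_p\\&+2p\,\Big\|\sum_x\mathbf A_x\otimes e_xe_x^\top\Big\|_p.\end{aligned}\tag{S3.1}$$

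Choose a uniformly random colouring $\chi:V\to T$, independent of $\zeta$. Let $\mathbf G_\chi$ be the part of $\mathbf G$ in which $\chi(i_z)=z$ for all $z\in T$. Each injective $i$ is retained with probability $k^{-k}$, so $\mathbf G=k^k\,\mathbb E_\chi\mathbf G_\chi$. By Minkowski's inequality, it suffices to bound $\mathbf G_\chi$ for each fixed $\chi$.

For fixed $\chi$, the $k$ colour classes carry independent families of variables, and $\mathbf G_\chi$ is linear in each family. Apply (S3.1) to one family conditionally on the others, and then apply Minkowski's inequality. Each of the three resulting matrices is again linear in every remaining family, so the step can be repeated.

After $k$ steps, each $z\in T$ has been assigned to the rows, to the columns, or to both. Let $T_1$ and $T_2$ be the sets assigned to the rows and to the columns. The corresponding term has coefficient
$$(p\eta)^{|T_1\triangle T_2|/2}(2p)^{|T_1\cap T_2|}\le2^k\eta^k(p/\eta)^{(|T_1|+|T_2|)/2}.$$
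Its matrix has nonnegative entries that are bounded by those of $\mathbf B^{T_1,T_2}$, and it has at most $n^{k+1}$ rows. Its Schatten norm is therefore at most
$$n^{(k+1)/p}\,\|\mathbf B^{T_1,T_2}\|=2^{(k+1)/4}\,\|\mathbf B^{T_1,T_2}\|.$$
Summing over $(T_1,T_2)$ completes the proof. $\square$

**Lemma 3** (Mirandola and Zémor, 2015, Section 2.3 and Theorem 3.3 of the arXiv version). *Let $\mathbb K$ be any field and $S$ a finite set. For a subspace $L\subset\mathbb K^S$, the stabilizer*
$$\operatorname{St}(L)=\{f\in\mathbb K^S:fL\subset L\}$$
*has a basis of indicator functions with disjoint supports. For nonzero subspaces $K,L\subset\mathbb K^S$, the span $KL$ of their coordinatewise products satisfies*
$$\dim KL\ge\dim K+\dim L-\dim\operatorname{St}(KL).$$
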